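\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Every number field lies in the trace field of a link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\G{\Gamma}
\def\H{\mathbb{H}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\OO{\mathcal{O}}
\def\RR{\mathcal{R}}
\def\LL{\mathcal{L}}
\def\QQ{\mathcal{Q}}
\def\TT{\mathcal{T}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{abstract}
We prove that every number field which contains $\sqrt{-1}$ and is closed under complex conjugation is the trace field of infinitely many pairwise incommensurable hyperbolic links in $S^3$. We also prove that a Schottky group lies in a hyperbolic link group if and only if its traces are algebraic.
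\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The traces of a lattice in $\PSL(2,\C)$ generate a number field \cite[Theorem 3.1.2]{MR}, but little is known about which numbers and which fields appear. Neumann \cite{Neu}, taking up an older question of his and Reid's, conjectured that every non-real number field is the invariant trace field of a hyperbolic $3$-manifold of finite volume. Our main result realizes a cofinal family of fields, and does so by link complements.

\begin{theorem}\label{main}
Let $k\subset\C$ be a number field that contains $i$ and is closed under complex conjugation. Then $k$ is the trace field of infinitely many pairwise incommensurable hyperbolic links in $S^3$. In particular, every number field is contained in the trace field of a hyperbolic link.
\end{theorem}

\noindent This follows from an embedding theorem.

\begin{theorem}\label{embed}
Let $k$ be as above, and let $\Delta<\PSL(2,k)$ be a non-trivial, torsion-free, convex cocompact Kleinian group. Suppose that $(\H^3\cup\Omega(\Delta))/\Delta$ embeds in $S^3$ and has connected boundary. Then there is a hyperbolic link complement $S^3\setminus L=\H^3/\pi$ with $\Delta<\pi<\PGL(2,k)$.
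\end{theorem}

\begin{corollary}\label{traces}
A Schottky group is contained in the group of a hyperbolic link if and only if its traces are algebraic. Every algebraic number outside $[-2,2]$ is the trace of an element of a hyperbolic link group.
\end{corollary}

Arithmetic manifolds realize the fields with exactly one complex place, and Neumann and Reid realized the non-real multiquadratic fields (see \cite[\S 3]{Neu}). For links, earlier results concern particular families, such as the fields $\Q(i\cos(\pi/n))$ in \cite{MMT}. Chesebro and DeBlois \cite{ChD} found infinitely many incommensurable links with a common trace field, and infinitely many links with non-integral trace. Reid and Rouse \cite{RR} found infinitely many knots with non-integral trace, the denominators being certified at the prime $2$. Corollary \ref{traces} says that, for links, algebraicity is the only restriction on a loxodromic trace.

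We use several known ideas. Brooks \cite{Br} closed up Kleinian groups by reflecting in circle patterns, after a small deformation that we cannot afford. Neumann \cite[\S 3]{Neu} proposed looking for the manifolds inside arithmetic quotients of higher rank. The finite models in \S\ref{supply} are built by Bowen's method \cite{Bo}. Correcting a small imbalance from a large supply of pieces is in the spirit of Kahn and Markovic \cite{KM}. The last step uses Agol's octahedral pieces \cite{Ag1}.

\section{The basic construction}\label{basic}

Write $k=F(i)$ with $F=k\cap\R$, and put
$$\OO=\OO_k[1/N],\qquad \RR=\OO\cap\R,\qquad \G=\PSL(2,\OO).$$
The integer $N$ is fixed in \S\ref{ring}. It can be taken divisible by any given primes, so we may assume that the group in Theorem \ref{embed} lies in $\G$. We write $u(t)$ for $z\mapsto z+t$.

\subsection{Blocks}\label{blocks}
A {\em block} is a finite disjoint union of geometrically finite manifolds $\H^3/\Delta$, where $\Delta<\G$ is torsion-free and is given up to conjugacy in $\G$. Topological statements refer to the compact manifold obtained by adding the conformal boundary and removing the cusps. Its boundary is made of a torus for each rank two cusp, an annulus for each rank one cusp, and the components of $\Omega(\Delta)/\Delta$, which we call {\em boundary surfaces}.

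Let $\Omega_0/\Phi$ be a boundary surface for which $\Phi$ is quasi-Fuchsian and $\Omega_0$ is one of the two components of $\Omega(\Phi)$. Its {\em type} is the $\G$-conjugacy class of $(\Phi,\Omega_0)$. The other component gives the {\em opposite} type.

Surfaces of opposite types can be glued by the Klein--Maskit combination theorems \cite[Chapter VII]{Mas}. Concretely, let $\omega:\H^3\to(0,1)$ be the harmonic measure of $\Omega_0$. If $\Omega(\Delta)$ has more than two components, as it will whenever we glue, then the sets $\{\omega\geq 1/2\}$ for different components are disjoint. We {\em truncate} the block by removing $\{\omega>1/2\}$. A neighborhood of the new boundary depends only on the type, and passing to the opposite type replaces $\omega$ by $1-\omega$. So truncated blocks fit together isometrically. If no cusp annuli close up into a torus, the result is again a block. Conversely, cutting a block along disjoint quasi-Fuchsian surfaces gives a block, and the two sides of each cut have opposite types.

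\subsection{Reduction to thrice-punctured spheres}
The work of the paper is in the following statement, which is proved in \S\ref{final}.

\begin{proposition}\label{maxcusp}
The group $\Delta$ of Theorem \ref{embed} lies in a torsion-free, geometrically finite subgroup of $\PGL(2,\OO)$ whose manifold $E$ embeds in $S^3$, has connected boundary, and has only thrice-punctured spheres as boundary surfaces.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{embed}]
The convex core of $E$ has totally geodesic boundary, and the cusp annuli define a pants decomposition of $\partial E$. By Fox \cite{Fox} we can re-embed $E$ in $S^3$ so that its complement is a handlebody. Write this as $\Sigma_0\times[-1,1]$ with $\Sigma_0$ planar. A pants decomposition of $\Sigma_0$ gives a second, symmetric, pants decomposition of $\partial E$.

The two decompositions differ by a sequence of elementary moves. Each move is realized by a hyperbolic piece made of one or two regular ideal octahedra and bounded by totally geodesic thrice-punctured spheres \cite[\S 2]{Ag1}. Attach these pieces to $E$ in turn. Then identify each pair of pants in $\Sigma_0\times\{1\}$ with the corresponding one in $\Sigma_0\times\{-1\}$. All the gluings can be made by isometries. The result is a complete finite volume hyperbolic structure on the complement in $S^3$ of a link, whose components are copies of the pants curves.

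Every piece has holonomy in $\PGL(2,k)$. Every gluing map takes three points of $\mathbb P^1(k)$ to three others, and so lies in $\PGL(2,k)$. Hence $\Delta<\pi<\PGL(2,k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{traces} and Theorem \ref{main}]
A Schottky group with algebraic traces is conjugate into $\PSL(2,k)$ for some Galois field $k$ containing $i$, and its manifold is a handlebody. So Theorem \ref{embed} applies. The converse is rigidity. An algebraic $\tau\notin[-2,2]$ is the trace of a generator of a Schottky group of rank one in $\PSL(2,\Q(\tau))$. This proves the corollary.

Now let $\tau$ generate $k$. The invariant trace field of the resulting link lies in $k$. For a link it equals the trace field \cite[Corollary 4.2.2]{MR}, which contains $\tau$, so both are $k$. We can make $\tau$ non-integral above any given rational prime. The primes above which a lattice has a non-integral trace form a finite set, and this set is a commensurability invariant. So infinitely many commensurability classes occur.
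\end{proof}

The plan for Proposition \ref{maxcusp} is as follows. In \S\ref{details} and \S\ref{caps} we cover any boundary surface with a circle pattern over $\OO$, leaving only holes from a fixed finite list. Reflecting gives a block whose boundary types come from a finite list, so matching them up is a problem in finite-dimensional linear algebra. It can be solved once there are blocks with very little boundary that contain many copies of given blocks. We run this argument twice. In \S\ref{lattice} it gives a lattice, with no control on the topology. In \S\ref{final} those lattices supply the copies, and we stay inside $S^3$.

\section{Details about circle patterns}\label{details}

We use two kinds of patterns of closed round discs in $\hat\C$. In a {\em right-angled pattern} each disc is white or black, and two discs that meet have different colors and orthogonal boundaries. In a {\em tangent pattern} two discs that meet form a {\em standard pair}, meaning a $\G$-translate of $\{\im z\leq0\}$, $\{\im z\geq1\}$. In \S\S\ref{beads}--\ref{linings} we make finitely many choices over $\Q(i)$, whose denominators will be absorbed in $N$.

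\subsection{Beads}\label{beads}
For each kind we specify a disc $A$ centered at $0$, a step $e$, and a contraction $\sigma(z)=\mu z+c$ with $1/\mu$ the square of an integer. Copies of $A$ are called {\em beads}. We join $A$ to $A+e$, and $A$ to $\sigma A$, as follows.

\medskip
\noindent{\em Right-angled patterns.} By Chebotarev's theorem, applied to complex conjugation, infinitely many primes $p\equiv3\pmod4$ have a place of degree one in $F$. Take four of them. Let $m_1$ be the product of two, and $m_2$ the product of the other two. Neither is a norm from $k$ to $F$. The white discs (for $j=1$) and black discs (for $j=2$) are the $\G$-translates of $\{|z|^2\leq m_jq^2\}$, with $q$ a unit of $\Z[1/N]$. Thus {\em their boundaries contain no point of $\mathbb P^1(k)$}.

Consider the quadric
\begin{equation}\label{quadric}
|d|^2=m_1+m_2\lambda^2,\qquad d\in\Q(i),\ \lambda\in\Q.
\end{equation}
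Over each $\Q_\ell$ one of the $m_j$ is a sum of two squares. So \eqref{quadric} is soluble over $\Q_\ell$ for all small $\lambda$ or for all large $\lambda$. By the Hasse principle and weak approximation, there is a solution with $\lambda$ small and positive and $d$ close to the positive real axis. Let $A=\{|z|^2\leq m_1\}$ and $e=2d$. The black disc with center $d$ and radius $\lambda\sqrt{m_2}$ is orthogonal to $A$ and $A+e$, and joins them.

Any other solution $(d',\lambda')$ gives a change of scale, because the same black disc is orthogonal to the image of $A$ under
\begin{equation}\label{scale}
z\mapsto d+(\lambda/\lambda')(z+d').
\end{equation}
We rotate $d'$ by an element of norm one so that it is nearly positive real. Iterating \eqref{scale} then gives a nearly straight chain in which only consecutive discs meet. There is a solution with $\lambda'/\lambda$ an integer greater than $1$: multiply $\re d+\lambda\sqrt{m_2}$ by a solution $\alpha+\beta\sqrt{m_2}$ of Pell's equation with $\beta$ highly divisible. For this solution let $\sigma$ be the square of the map \eqref{scale}.

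\medskip
\noindent{\em Tangent patterns.} Let $A=\{|z|\leq1/2\}$, $e=1$ and $\sigma(z)=(z+25)/49$. Then $A$ is tangent to $A+e$ and to $\sigma A$. Both pairs are standard. Indeed, $z\mapsto i/(1+iz)$ cyclically permutes the {\em standard triple} $\{\im z\leq0\}$, $\{\im z\geq1\}$, $\{|z-i/2|\leq1/2\}$. Hence tangent Ford discs form a standard pair, and so do $A$ and $A+1$. Sending the points of tangency to $\infty$ turns our two pairs into parallel strips of widths $2$ and $50$, and the ratio is a square.

\subsection{Tails, hubs and connectors}\label{tails}
Let $\rho=((3+4i)/5)^2$, $\LL=e(\Z+\rho\Z)$ and $\LL_\infty=\bigcup_j\mu^j\LL$. Take a path in the rhombic grid $\LL$ in which only consecutive vertices are adjacent. Putting a bead at each vertex gives a pattern, which we call a {\em grid path}.

A {\em tail} is the infinite chain with beads $\tau+\sigma^jA$ for $j\geq j_0$, where $\tau\in\LL_\infty$. It converges to a point, its {\em tip}. Tails are permuted by $\sigma$ and by $\LL_\infty$. For $g\in\G$, a {\em $g$-tail} is the image of a tail under $g$. A {\em connector from $g$ to $g'$} is a chain made of a $g$-tail, a $g'$-tail and finitely many discs between them.

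Two $g$-tails can be {\em spliced} along any arc that joins their tips, leaves each tip in the forward direction, and otherwise misses the pattern and $g(\infty)$. To see this take $g=1$. For large $j$, the $j$th beads of the two tails lie on one translate of the grid $\mu^j\LL$. Discard the later beads, and join these two by a scaled grid path close to the arc.

We need three particular patterns.
\begin{itemize}
\item The {\em hub} is $A$ with its tail and the images of that tail under rotation by $\rho$ and $\bar\rho$.
\item Let $r$ be the radius of $A$, and choose positive rationals with $c_0^2-n_0^2=r^2$. The involution $w(z)=n_0^2/z$ preserves $A+c_0$, and the rest of the tail of this bead lies in $|z|>n_0$. This tail and its $w$-image form the {\em inversion connector}. It goes from $u(c_0)$ to $wu(c_0)$ and misses $0$ and $\infty$.
\item For tangent patterns only, the {\em row} consists of the beads $A+j$, $j\in\Z$, each with its tail rotated downward by $-\rho$.
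\end{itemize}

\subsection{Linings}\label{linings}
In tangent patterns we line the beads with much smaller discs. Normalize a bead over $\Q(i)$ to be the lower half-plane. The discs forming a standard pair with it over $\Q(i)$ are then based at rational points and have diameter $a^2$ with $a\in\Q_{>0}$. Two of them are tangent when their base points are $aa'$ apart, and then the three discs form a standard triple.

On each side of each point where two beads touch, put a very small disc that makes a standard triple with them. Do this in the same way for similar pairs. Along the arc of a bead between two such corner discs, insert a chain of very small discs with diameters $a_j^2$ and ratios $a_{j+1}/a_j$ near $1$. The chain closes up when $\sum a_ja_{j+1}$ equals a given rational number. This is linear in each $a_j$, so it can be arranged.

Up to $\G$, only finitely many arrangements of a bead with its neighbors occur in \S\ref{tails}, splices included. We fix a thin lining for each. From now on tangent patterns are lined on all sides, except that the row is not lined from above. The triangular gaps are regarded as part of the pattern. The purpose of the lining is the following property.
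\begin{itemize}
\item[$(*)$] Each disc meets the boundary of the remaining complementary regions in at most one arc. Each tangency on that boundary has a triangular gap on its other side.
\end{itemize}

\subsection{The choice of $N$}\label{ring}
Choose $\epsilon\in k$ near $i$ with $|\epsilon|=1$ and $k=\Q(i,\epsilon^2)$. One can take $(\theta+i)/(\theta-i)$ for a generic $\theta\in F$ near $1$. Take $N_0$ divisible by $210m_1m_2$, by the given primes, and by enough others that the following hold whenever every prime of $N_0$ divides $N$.
\begin{itemize}
\item All the choices above are defined over $\OO$, and $e,\lambda,\mu,n_0,\epsilon$ are units.
\item $\OO$ is a principal ideal domain and equals $\Z[1/N][i,\epsilon^2]$.
\item $\RR$ is generated as a ring by the squares of its units.
\end{itemize}
By weak approximation, \eqref{quadric} has a solution $(d'',\lambda'')$ close to $(d,\lambda)$ such that $\lambda''$ and $\lambda$ have different valuations at each prime of $N_0$. Let $N$ be the product of all primes at which their valuations differ. Then
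$$\Z[(\lambda/\lambda'')^{\pm2}]=\Z[1/N].$$
Since $|d''|^2\in\Z[1/N]$, multiplying by an element of norm one puts $d''$ in $\Z[i][1/N]$. A power of $\rho$ then makes it nearly positive real again.

Note that $\OO=\RR+i\RR$ is additively generated by units, and that the units are dense in $\C$.

\subsection{Connectors exist everywhere}

\begin{proposition}\label{connect}
For either kind of pattern, any $g,g'\in\G$, and any non-empty open set $U\subset\hat\C$, there is a connector from $g$ to $g'$ in $U$.
\end{proposition}

\begin{proof}
{\em Step 1: translations.} Let $\TT$ be the set of $t\in\OO$ for which there is a connector from $1$ to $u(t)$ contained in $\C$. Translating by $\LL$ moves such a connector arbitrarily close to $\infty$. By splicing, $\TT$ is a group containing $\LL$. We claim that $\TT=\OO$.

Suppose a connector in $\C$ goes from $1$ to an affine map $b$ with multiplier $\beta$, and let $t\in\TT$ be large. The translate of this connector by $\beta t$ is disjoint from it, and goes from $u(\beta t)$ to $bu(t)$. Far from both there is a connector from $b$ to $bu(t)$. Splicing the three shows that $\beta t\in\TT$. Large elements generate $\TT$, and the same argument applies to $b^{-1}$. So $\TT$ is a $\Z[\beta^{\pm1}]$-module.

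For right-angled patterns, a bead with one tail and a rotated tail gives $\beta=\epsilon^2$. Two steps \eqref{scale} using $(d'',\lambda'')$, taken in the direction opposite to the first tail, give $\beta=-(\lambda/\lambda'')^2$. Since $e,e\rho\in\TT$, the claim follows.

For tangent patterns, take a connector from $1$ to $1$ containing two horizontal steps that differ by $24i=25\rho+7$. At each of these steps omit the lining on the right of the first bead and on the left of the second, keeping the corner discs. Property $(*)$ still holds. We may now move the part of the connector beyond either tangency by any small parabolic in $\G$ that preserves the two beads there.

The two tangencies have a common tangent line. In the affine coordinate placing them at $0$ and $1$, the available parabolics are
$$\begin{pmatrix}1&0\\ t&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1+t'&-t'\\ t'&1-t'\end{pmatrix},\qquad t,t'\in\RR\ \text{small}.$$
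If $1+t'$ is a unit and $t=-t'/(1+t')$, their product is affine with multiplier $(1+t')^2$. The positive units of $\RR$ are dense in $\R_{>0}$, so they are generated by those near $1$. Hence $\TT$ is an $\RR$-module containing $1$ and $\rho$, and the claim follows.

\smallskip
{\em Step 2: moves.} We may assume that $U$ is connected. Consider the moves
$$g\to gu(t)\quad\text{if }g(\infty)\in U,\qquad\qquad g\to gw\quad\text{if }g(\infty),g(0)\in U.$$
Each is realized by a sequence of disjoint connectors that lie arbitrarily near the indicated points and miss them. For the first move this is Step 1. For the second take $g=1$, and dilate the inversion connector by $\mu^{-j}$. A dilation by a power of $\mu$ is a translation times a power of $\sigma$. So we get a connector near $\infty$ from some $u(t)$ to some $wu(t')$, and Step 1 removes $t$ and $t'$. Any finite sequence of moves is therefore realized by disjoint connectors in $U$. These can be spliced in $U$ into one.

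\smallskip
{\em Step 3: the Farey graph.} Consider the graph with vertex set $\G(\infty)$ and edges $\{g(\infty),g(0)\}$. It is connected, because $\SL(2,\OO)$ is generated by elementary matrices when $\OO$ has infinitely many units \cite{Va}.

The subgraph spanned by the vertices in $U$ is also connected. Take a path between two such vertices. The common neighbors of $\infty$ and $0$ are the units, which are dense. So we can insert vertices until each vertex outside $U$ lies between two vertices in $U$. Move such an outside vertex to $\infty$. Its two neighbors become points of $\OO$. Since $\OO$ contains $1/2$ and is additively generated by units, they can be joined inside the image of $U$ by steps that are small units.

Paths in this subgraph lift to sequences of moves. Going around the triangle $\infty,x,x+s$, with $x$ large and $s$ a unit, multiplies $g$ by an affine map with multiplier $-s^2/n_0^2$. This is an arbitrary square of a unit. So the moves connect any two elements of $\G$ that send $\infty$ into $U$.

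\smallskip
{\em Step 4.} It remains to connect an arbitrary $g$ to such an element, and we may take $g=1$. Step 2, applied in $\hat\C$, gives a connector from $1$ to $w$ missing $0$ and $\infty$. For suitable $\tau\in\LL_\infty$ and large $j$, its image under $u(\tau)\sigma^j$ lies in $U$. It goes from $1$ to an element that sends $\infty$ to a point of $U$ off the connector. Do the same for $g'$, and apply Steps 2 and 3 in the complement of these two connectors.
\end{proof}

We can now {\em draw} any embedded graph. Replace each vertex by a small tree so that the graph is trivalent. Put a tiny $\G$-translate of the hub at each vertex. Then splice in connectors, inside disjoint thin neighborhoods of the edges.

\section{Capping a boundary surface}\label{caps}

\subsection{Caps and doubles}\label{doubles}
A {\em ring} is a cyclic chain of at least five discs in which only consecutive discs meet, together with a choice of one complementary region, its {\em inside}. A rank one cusp is {\em standard} if its group is $\G$-conjugate to $\langle u(j)\rangle$ for some $j\in\{1,m_1,m_2,m_1m_2\}$.

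A {\em cap} on a boundary surface $\Sigma=\Omega_0/\Phi$ is a $\Phi$-invariant pattern in $\Omega_0$, finite modulo $\Phi$ and obtained by drawing a graph, whose complementary regions are insides of rings. If $\Sigma$ has punctures, we require that they are standard and that the pattern is tangent. Each puncture is then encircled by a copy of the row, and the region above the row is also allowed.

The group $\G$ is normalized by $\PGL(2,\OO)$ and by complex conjugation. Modulo $\G$, the reflections in white discs, in black discs, and in discs of tangent patterns are respectively
$$z\mapsto m_1\bar z,\qquad z\mapsto m_2\bar z,\qquad z\mapsto\bar z.$$
These are commuting involutions modulo $\G$. An image of a block under a product of such reflections will be called a {\em mirror image}. Mirror images of standard cusps are standard.

Suppose that some boundary surfaces of $\H^3/\Delta$ have caps, all of one kind. Remove the half-spaces over the discs. In the tangent case, double along the resulting faces. In the right-angled case, double along the white faces and then along the black faces. By Poincar\'e's polyhedron theorem and the last paragraph, this gives a block, the {\em double}.

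Each ring contributes one quasi-Fuchsian boundary surface to the double. Its type depends only on the $\G$-orbit of the ring, and exchanging inside and outside gives the opposite type. Each triangular gap and each row contributes a thrice-punctured sphere. The cusps created at tangencies are standard, since $2i=(1+i)^2$.

Suppose that a ring and its inside lie in a round disc. Then so does the corresponding component of the new domain of discontinuity. So truncating there removes only points of the half-space over that disc.

\subsection{Depth}\label{depth}
Consider the places of $k$ that are infinite or divide $N$. Let $G=\PSL(2,\C)$ correspond to the given embedding, and let $H$ be the product of the groups $\PSL(2,k_v)$ at the other places. Then $\G$ is a lattice in $G\times H$. Let $Y$ be the product of hyperbolic spaces and Bruhat--Tits trees on which $H$ acts.

A point of $\H^3\times Y$ determines a norm on each $k_v^2$, scaled so that the maximum of $|\det(a,a')|_v/\|a\|_v\|a'\|_v$ is $1$. (At complex places norms and absolute values are squared.) For $\xi\in\mathbb P^1(k)$ put
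$$b_\xi=-\log\min\Big\{\prod_v\|a\|_v:\ 0\neq a\in\OO^2\text{ on the line }\xi\Big\}.$$
This is a sum of multiples of Busemann functions, increasing toward $\xi$ in each factor. The product formula gives $b_\xi+b_{\xi'}\leq0$ for $\xi\neq\xi'$. The {\em depth} of a point is $\sup_\xi b_\xi$. The group $\G$ acts properly on $\H^3\times Y$, and by Mahler's criterion it acts cocompactly on the points of depth at most any given number. Our reflections also act, and they preserve depth.

Fix a prime $\mathfrak p$ above $2$. Suppose that $b_\xi(x,y)>0$, and that we are given a line in the $\mathfrak p$-tree which ends at $\xi$ and contains the coordinate $y_{\mathfrak p}$. To {\em push} $y$ is to slide $y_{\mathfrak p}$ along this line, away from $\xi$, until $b_\xi=0$. The result has depth $0$, and the distance moved is proportional to $b_\xi(x,y)$.

\subsection{Finitely many rings suffice}
Let $\Sigma=\Omega_0/\Phi$ be a boundary surface and $(p,y):\Omega_0\to\H^3\times Y$ an equivariant map. Let $ds_p$ be the conformal metric that agrees at $z$ with the visual metric from $p(z)$. We say that $(p,y)$ is {\em $K$-controlled} if it is $K$-Lipschitz for $ds_p$, its values have depth at most $K$, and for each $z$ the visual disc of radius $1/K$ about $z$, seen from $p(z)$, lies in $\Omega_0$ and embeds in $\Sigma$. If $\Sigma$ is closed, any equivariant Lipschitz $p$ belongs to a $K$-controlled pair for some $K$, because $Y$ is contractible.

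\begin{proposition}\label{cap}
There is a finite set $\QQ$ of $\G$-orbits of rings with the following properties.
\begin{enumerate}
\item[(a)] If $\Sigma$ is closed and $(p,y)$ is $K$-controlled, then $\Sigma$ has a cap of either kind with at most $C(K)\area(\Sigma,ds_p)$ rings, all in $\QQ$. Each ring lies, with its inside, in the visual disc of radius $1$ about some $z$, seen from $p(z)$.
\item[(b)] If the punctures of $\Sigma$ are standard, then $\Sigma$ has a tangent cap with all rings in $\QQ$.
\end{enumerate}
\end{proposition}

When $p$ is the nearest point retraction to a convex submanifold $X$, the half-spaces over the discs in (a) miss $X$. So the truncated double contains $X$ and its mirror images.

\begin{proof}
(a) Let $x(z)$ be the point at distance $t$ from $p(z)$ in the direction of $z$, where $t$ is large in terms of $K$. Then $ds_x=e^tds_p$. For $ds_x$, the maps $x$ and $y$ have Lipschitz constants independent of $K$. Replace $y_{\mathfrak p}(z)$ by a nearest vertex, equivariantly.

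Let $E_\xi=\{z:b_\xi(x(z),y(z))>0\}$. Suppose that $z\in E_\xi$, and let $\vartheta$ be the angle at $p(z)$ between $z$ and $\xi$. From $p(z)$ to $x(z)$ the Busemann function of $\xi$ increases by $-\log(\cosh t-\sinh t\cos\vartheta)$. Since $(p,y)$ has bounded depth, $\vartheta\leq C(K)e^{-t/2}$. Thus $\xi\in\Omega_0$, so $\xi$ has trivial stabilizer in $\Phi$, and $E_\xi$ has tiny $ds_p$-diameter. On $E_\xi$ the values of $y_{\mathfrak p}$ therefore lie in one edge, and hence on one line ending at $\xi$.

Choose these lines equivariantly, and push. Now $(x,y)$ has depth at most $0$, and it sends points at $ds_x$-distance at most $1$ to points at bounded distance. From here on, all bounds depend only on $\G$.

Take a maximal invariant $\eta$-separated set in $\Omega_0$, with $\eta$ small. At scale $\eta$, the metric $ds_x$ is Euclidean up to a factor $1+O(\eta)$ in a suitable M\"obius chart. So the Delaunay cells of this set, cut by diagonals if necessary, form a triangulation with sides between $\eta/2$ and $3\eta$ and angles at least $25^\circ$.

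For each vertex $v$ choose $\gamma_v\in\G$, equivariantly, so that $\gamma_v^{-1}(x(v),y(v))$ lies in a fixed compact set. For adjacent vertices, $\gamma_v^{-1}\gamma_{v'}$ lies in a fixed finite set. Move each $v$ by much less than $\eta$, so that $\gamma_v^{-1}v$ lies in a fixed finite subset of $\hat\C$. Make each edge a great circle arc in the chart $\gamma_v$ of one of its ends. These charts have bounded distortion, so for small $\eta$ we still have an embedded triangulation.

Up to $\G$ there are now only finitely many possibilities for the triangulation, with its labels $\gamma_v$, within any fixed number of edges of a vertex. Draw the $1$-skeleton, first at the vertices and then along the edges. Make each choice once for each possible local picture, and transport it by $\G$. There is one ring for each triangle, and the rings lie in finitely many orbits, independently of $\Sigma$. The bounds on their number and size are immediate.

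\smallskip
(b) At each puncture use an element of $\G$ to arrange that the cusp group is $\langle u(j)\rangle$ and that $\{\im z\geq-4\}$ covers a neighborhood of the puncture. We take these neighborhoods to be disjoint. On this half-plane let $p(z)=(z,1)$ in the upper half-space. Let $y(z)$ be $(\re z,1)$ in each hyperbolic factor and the base vertex in each tree. Then $b_\infty(p,y)=0$. Extend $(p,y)$ over the compact remainder of $\Sigma$.

Define $x$ as before, except that on these half-planes
$$x(z)=\big(z,\ \max\{e^{-t},\min\{1,1+\im z\}\}\big).$$
The Lipschitz bounds still hold. There $b_\xi(p,y)\leq0$ for all $\xi$, so a point $z\in E_\xi$ of such a half-plane has $|z-\xi|<1$. Hence each $E_\xi$ is either tiny or contained in one half-plane, where $y_{\mathfrak p}$ is constant. We push and triangulate as before.

Choose an edge loop around each puncture in the band $0\leq\im z\leq1$, and discard everything above it. Put the row along $\im z=3$, and join each of its tails to the loop by a new edge. The band contains a bounded number of vertices modulo $u(j)$, so this adds finitely many local pictures.
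\end{proof}

\section{Proving that a block lies in a lattice}\label{lattice}

All patterns in this section are right-angled. Our goal is the following.

\begin{proposition}\label{close}
Let $M$ be a connected block without rank one cusps, and let $X$ be the $r$-neighborhood of its convex core, for any $r\geq1$. Then there is a connected block of finite volume that contains disjoint isometric copies of $X$ and of mirror images of $X$, at least one in all, and has no cusps outside these copies.
\end{proposition}

Let $\mathcal V$ be the rational vector space generated by the types of closed surfaces, with opposite types being negatives of each other. A block $W$ with closed quasi-Fuchsian boundary surfaces has a boundary $\partial W\in\mathcal V$. A {\em polyhedral block} is the double of a cap on $\hat\C$, for the trivial group, with at least three rings. It is $\G$-equivalent to its images under white and black reflections.

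\subsection{Homology}

\begin{lemma}\label{homology}
Let $\Sigma_1,\dots,\Sigma_s$ be closed boundary surfaces. They have caps with arbitrarily small rings, not necessarily in $\QQ$, with the following property. Let $\kappa_j\in\mathcal V$ be the sum of the types of the rings on $\Sigma_j$. If $\sum a_j[\Sigma_j]=0$ in $H_2(\G;\Q)$, then $\sum a_j\kappa_j$ is a linear combination of boundaries of polyhedral blocks.
\end{lemma}

\begin{proof}
Triangulate the $\Sigma_j$ smoothly. Include them in a finite simplicial $3$-complex $\mathcal K$, mapping to $B\G$, in which all such combinations bound. Let $\widetilde{\mathcal K}$ be its $\G$-cover, and choose an equivariant Lipschitz map $x:\widetilde{\mathcal K}\to\H^3$. Since $\hat\C$ is simply connected, the developing maps of the $\Sigma_j$ extend to an equivariant Lipschitz map $f$ to $\hat\C$, defined outside a ball in each $3$-simplex. Extend $f$ to these balls by constants, discontinuously, and arrange that $x$ is constant on slightly larger balls.

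Subdivide $\mathcal K$ edgewise, with mesh $\delta$. The shapes of the simplices and the valences stay bounded as $\delta\to0$. Move the $f$-images of the vertices by a small multiple of $\delta$, one orbit at a time, as in Thurston's jiggling lemma \cite{Th}. Each vertex need only avoid thin neighborhoods of boundedly many points and lines. So we can arrange that all images are in general position, and that each triangle missing the smaller balls has an image whose altitudes are at least a fixed multiple of $\delta$.

Represent each edge by the shorter great circle arc for the visual metric from $x(v)$, where $v$ is one of its ends. On a simplex inside a larger ball these metrics coincide. On any other simplex the arcs have length $O(\delta)$ and bounded curvature in a common chart. So for small $\delta$, each triangle is represented by a Jordan curve, and the edges of each tetrahedron have at most one crossing, between opposite edges. On each $\Sigma_j$ we obtain an embedded triangulation.

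Draw the vertices and edges equivariantly, so thinly that no new intersections arise within any simplex. This gives the caps. It also assigns to each oriented triangle $abc$ a ring, with inside on the left, and hence a type $[abc]\in\mathcal V$.

It suffices to show that the boundary of each tetrahedron is sent into the span of the polyhedral boundaries. If its edges do not cross, its four rings are those of one polyhedral block. If $ac$ crosses $bd$, omit each of these edges in turn. This gives two polyhedral blocks, whose boundaries are, up to sign,
$$[abc]+[acd]-[abcd]\qquad\text{and}\qquad[abd]+[bcd]-[abcd].$$
Their difference is the boundary of the tetrahedron, up to sign.
\end{proof}

\subsection{Blocks with little boundary}\label{supply}

\begin{lemma}\label{many}
Let $B_1,\dots,B_l$ be polyhedral blocks and let $\theta>0$. There are $\nu\geq1$ and a block $W$ without cusps such that $W$ has at most $\theta\nu$ boundary surfaces, all coming from rings in $\QQ$, and the truncation of $W$ contains $\nu$ disjoint copies of each truncated $B_j$.
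\end{lemma}

\begin{proof}
Constants $C$ depend only on $\G$ and the $B_j$.

\smallskip
{\em Step 1: an arrangement of planes.} Use $\G$ to move the patterns of the $B_j$ far apart, and let $\mathcal A$ be the set of all their planes. Enclose each truncated polyhedron in a ball that misses the other balls and the planes of the other patterns. Let $J$ be the union of these balls. Let $\mathcal U$ be a small neighborhood of $1$ in $H$. For $h\in H$, let $\G(h)$ be the set of $\gamma\in\G$ whose image in $H$ lies in $h\,\mathcal U$. Fix $y_0\in Y$. We claim that the planes $\gamma a$, for $\gamma\in\G(h)$ and $a\in\mathcal A$, have the following properties.
\begin{enumerate}
\item[(i)] Two distinct planes are orthogonal and of different colors, or are at distance at least a constant $c_1>0$.
\item[(ii)] The sets $\gamma J$ are disjoint, and $\gamma J$ meets only planes of $\gamma\mathcal A$.
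\item[(iii)] If $x$ lies on one of the planes, then $(x,hy_0)$ has depth at most $C$, and reflection in that plane moves $hy_0$ by at most $C$.
\end{enumerate}

Represent planes by Hermitian forms over $\OO$, with the inner product given by the determinant. Let $\gamma\in\G$ be close to $1$ in $H$. Then $\langle\gamma a,a'\rangle-\langle a,a'\rangle\in\RR$ is small at all places except the given one, so it is zero or large. Thus $\gamma a$ and $a'$ are far apart, or have the same inner product as $a$ and $a'$. If $a=a'$, the latter means that they coincide or are tangent at a point of $\mathbb P^1(k)$. Our circles contain no such point, so (i) holds.

If $\gamma a$ meets $J$, then its form is bounded at the given place and close to $a$ at the others, so $\gamma a=a$. Likewise $\gamma J\cap J\neq\emptyset$ forces $\gamma=1$. This gives (ii).

In (iii), the form of the plane is bounded at every place for the norms given by $(x,hy_0)$. It does not vanish on non-zero vectors of $\OO^2$, so the product formula bounds the depth. The last assertion holds because $\gamma^{-1}h$ lies in a compact set.

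\smallskip
{\em Step 2: random configurations.} A {\em configuration} consists of $(g,h)\in G\times H$ and, for each $\xi$, a line in the $\mathfrak p$-tree through $(hy_0)_{\mathfrak p}$ ending at $\xi$. It determines the planes and the sets $\gamma J$ above. It also determines a $C$-Lipschitz map $y:\H^3\to Y$ with $(x,y(x))$ of depth at most $0$, obtained by pushing $hy_0$.

Use Haar measure for $(g,h)$, and choose the lines independently and uniformly. This gives a probability measure on configurations modulo $\G$, invariant under right translation of $g$. Fix $o\in J$. By unfolding, for $D\subset\H^3$ the expected number of $\gamma\in\G(h)$ with $\gamma o\in gD$ is $c_2\vol(D)$, for a constant $c_2>0$.

\smallskip
{\em Step 3: a handlebody with little boundary.} For a convex set $X$ invariant under a given group, let $s(X)$ be the least number of orbits of unit balls that cover $\partial X$. For any $\theta'>0$ there are a Schottky group $\Lambda<G$, with translation lengths at least $2$, and an invariant cocompact convex set $X_0$ with
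$$s(X_0)\leq\theta'V,\qquad\text{where } V=\vol(X_0/\Lambda).$$

Indeed, convex cores of quasi-Fuchsian groups of genus two have boundary area $8\pi$ and unbounded volume \cite{Brock}. Take one of large volume, and pass to a finite cover with no geodesic shorter than $2$. Its boundary is then covered by a number of unit balls proportional to the area. In the infinite cyclic cover dual to a non-separating curve, take many consecutive sheets. Let $\Lambda$ be their fundamental group, which is free, and let $X_0$ be the convex hull of a lift of them. This lift is quasiconvex with a constant independent of the number of sheets. So the two ends contribute only a bounded amount to $s(X_0)$.

\smallskip
{\em Step 4: a finite model.} Fix a free basis of $\Lambda$, and a compact fundamental domain $D$ for $X_0$ whose boundary has measure zero. Let $r_0$ be large and $\varepsilon$ small in terms of $\Lambda$. Divide the configurations modulo $\G$ into countably many Borel classes, so that two in the same class have representatives with the following properties. Their elements $g$ are $\varepsilon$-close. On the $r_0$-ball about $go$, they have the same planes and sets $\gamma J$, and their maps $y$ are $\varepsilon$-close.

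For a generator $\alpha$, the classes of a random configuration and of its right translate by $\alpha$ have the same distribution. By rounding their joint distribution, we build a finite graph $\Theta$ with $n$ vertices, labeled by classes in nearly the correct proportions. Each generator acts on the vertices by a partial injection, each edge is modeled on an actual configuration and its translate, and all but $\varepsilon n$ vertices have full valence. We treat the components of $\Theta$ separately and add the counts.

Developing along the universal cover of $\Theta$ gives a homomorphism $\pi_1\Theta\to\G$ and an equivariant choice of a configuration at each vertex $t$. Their elements $g_t\in G$ satisfy $g_{t\alpha}\approx g_t\alpha$, and adjacent configurations agree in the above sense on a ball of radius nearly $r_0$. By the local-to-global principle for quasigeodesics, $t\mapsto g_to$ is a quasi-isometric embedding, with constants depending only on $\Lambda$. So $\pi_1\Theta$ acts as a convex cocompact group, and for small $\varepsilon$ its translation lengths are at least $1$.

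Let $X'$ be the convex hull of $\bigcup g_tD$. Near each vertex $t$ that is far from all vertices of deficient valence, $X'$ is within distance $1$ of $g_tX_0$. Any geodesic segment near $X'$ follows a path in the tree. So for large $r_0$, the local data patch together on the $C$-neighborhood of $X'$. They give planes, sets $\gamma J$, and a coarsely Lipschitz map $y$ of bounded depth, with constants independent of $\Lambda$. For small $\theta'$ and $\varepsilon$,
\begin{equation}\label{counts}
s(X')\leq C\theta'nV,\qquad \#\{\text{orbits of sets }\gamma J\subset X'\}\geq c_2nV/2.
\end{equation}

Keep only the planes that meet $X'$. Suppose that two of them come within $c_1$ of each other somewhere. By thinness of triangles, both pass within a bounded distance of one point of $X'$. They therefore belong to a common configuration. So (i) holds for the kept planes throughout $\H^3$.

\smallskip
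{\em Step 5: reflecting.} Let $\Pi$ be a chamber of these planes that contains one of the truncated polyhedra counted in \eqref{counts}. Divide $\Pi$ by its stabilizer in $\pi_1\Theta$, and double along the white walls and then the black walls. Each of our truncated polyhedra in $\Pi$ becomes a truncated $B_j$.

We claim that the convex hull of all reflected copies of $X'\cap\Pi$ folds into the $C$-neighborhood of $X'$. A segment between two copies folds to a billiard path in $\Pi$ with ends in $X'$. Along this path let $\psi=\sinh d(\cdot,X')$. Between reflections $\psi''\geq\psi$. At a point outside $X'$, the function $\psi$ agrees to first order with the Lorentz product with the unit normal of a supporting plane. A wall through that point meets $X'$, and so meets the supporting plane. Hence the derivative of $\psi$ normal to the wall is at most $1$ in absolute value, and each reflection changes $\psi'$ by at most $2$. By (i) there are at most $C$ reflections per unit length. So at a large maximum $t_0$ we have
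$$2\psi(t_0)\geq\psi(t_0-1)+\psi(t_0+1)\geq2\cosh(1)\,\psi(t_0)-C.$$
This bounds $\psi$ and proves the claim.

Let $X''$ be the $1$-neighborhood of this hull. It has compact quotient, and $\partial X''$ folds into the $C$-neighborhood of $\partial X'$. A unit ball meets boundedly many chambers. So the total area of the quotients of the surfaces $\partial X''$, over all orbits of chambers $\Pi$, is at most $Cs(X')$.

Translation lengths in the doubled manifolds are at least $\min\{1,c_1\}$, since a shorter billiard path meets at most two walls, once each. Extend $y$ by the reflections. By (iii) it remains coarsely Lipschitz, and taking barycenters over unit balls in the $\mathrm{CAT}(0)$ space $Y$ makes it Lipschitz. If $p$ is the nearest point retraction to $X''$, then $(p,y\circ p)$ is $C$-controlled, and $ds_p$ is comparable to the metric on $\partial X''$.

Cap by Proposition \ref{cap}(a), and let $W$ be the union of the doubles. It has at most $Cs(X')$ boundary surfaces. By \eqref{counts}, it has the required properties when $\theta'$ is small.
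\end{proof}

\subsection{Proof of Proposition \ref{close}}
Cap $M$ by Proposition \ref{cap}(a), using the retraction to $X$, and let $M'$ be the double. Apply Lemma \ref{homology} to the surfaces $\Sigma_1,\dots,\Sigma_s$ given by the right-angled rings of $\QQ$. Take the new rings so small that capping and doubling a block along these surfaces leaves its truncation intact.

The boundary surfaces of a block without rank one cusps sum to zero in $H_2(\G;\Q)$. Indeed, their sum is homologous to a sum of cusp tori. Each torus group is conjugate to a group of translations, and conjugation by $z\mapsto4z$ both preserves its class and multiplies it by $16$.

The null-homologous vectors $(a_j)$ form a finite-dimensional space. So the corresponding sums $\sum a_j\kappa_j$ all lie in the span of finitely many polyhedral boundaries $\partial B_1,\dots,\partial B_l$. Take $W$ and $\nu$ from Lemma \ref{many} for these $B_j$. By using several copies of $W$ we can make $\nu$ large. Cap $M'\sqcup W$ with the caps of Lemma \ref{homology}, and let $W'$ be the double. Then
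$$\partial W'=\sum q_j\,\partial B_j,\qquad q_j\in\Q,\quad |q_j|\leq C(1+\theta\nu),$$
with $C$ independent of $\theta$ and $\nu$. So we can arrange that $|q_j|<\nu$.

Let $t$ be a common denominator of the $q_j$, and take $t$ copies of the truncated $W'$. If $q_j>0$, cut out $tq_j$ copies of the truncated $B_j$. If $q_j<0$, add $t|q_j|$ new copies. The total boundary is now zero in $\mathcal V$. Take two copies of everything, to allow for types that are their own opposites. The boundary surfaces can then be glued in opposite pairs. The result has no boundary and is compact outside the copies of $X$ and its mirror images. Take a component containing $X$. \qed

\section{Proving Proposition \ref{maxcusp}}\label{final}

All caps in this section are tangent, with rings in $\QQ$.

\subsection{Good blocks}
A {\em port type} is a type conjugate under $\PGL(2,\OO)$ to that of a tangent ring in $\QQ$. A block is {\em good} if its cusps are standard of rank one, and its boundary surfaces are divided into thrice-punctured spheres, {\em ports} (of port type) and {\em sockets} (opposite to a port type), so that the following hold.
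\begin{enumerate}
\item Each cusp annulus adjacent to a port has a thrice-punctured sphere on its other side.
\item The block is obtained by attaching $1$-handles, away from the ports and sockets, to a disjoint union of pieces of two sorts. There is a product $\Sigma\times[0,1]$ for each port $\Sigma=\Sigma\times\{0\}$. The other pieces embed in $S^3$, have connected boundary, and carry the sockets.
\end{enumerate}
By (2), a connected good block embeds in $S^3$ and has connected boundary.

Gluing ports to sockets preserves these conditions, whatever the pattern of the gluing. By (1), no cusp annuli close up. In (2), each glued product is absorbed as a collar of the piece carrying the socket.

Suppose that $Z$ is a block whose cusps are standard of rank one, and whose components embed in $S^3$ and have connected boundary. Cap some of its boundary surfaces, leaving only thrice-punctured spheres and sockets. {\em Then the double is good}, with the rings as ports.

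Indeed, (1) follows from $(*)$. For (2), the double is two copies of $Z$ glued along disjoint discs, the faces. The inside of a ring together with its faces is a disc in $\partial Z$, and by $(*)$ these discs are disjoint for different rings. Split off from each copy of $Z$ a ball under each such disc. The two balls belonging to a ring are glued along its faces, and form $\Sigma\times[0,1]$.

For a good block $P$, let $\mathbf v(P)$ be the vector counting its ports by their $\PGL(2,\OO)$-conjugacy classes. It lies in a fixed finite-dimensional space. Each port is symmetric under a reflection, so mirror images of $P$ are good and have the same vector.

\subsection{A supply of sockets}

\begin{lemma}\label{sockets}
Let $P$ be a connected good block with ports and without sockets. There are an integer $m\geq1$ and a vector $\mathbf b$ such that, for all large $n$, there is a good block $P^{(n)}$ with $\mathbf v(P^{(n)})=\mathbf b$, whose sockets are exactly the opposites of the ports of $mn$ copies or mirror images of $P$.
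\end{lemma}

\begin{proof}
At each cusp of $P$, adjoin a long translation from $\G$ in the transverse direction. By Klein--Maskit combination this gives a block $P^+$ whose cusps have rank two. The boundary surfaces of $P$ embed in $P^+$, where they separate a copy of $P$ from a collar $\partial P\times[0,1]$.

Apply Proposition \ref{close} to $P^+$, with $r$ large. Cut the resulting manifold along the boundary surfaces of all the copies and mirror images of $P$, and discard those. What remains is a connected block $M_0$. Its cusps are standard of rank one, its boundary surfaces are sockets and thrice-punctured spheres, and each of its boundary components is a copy of $\partial P$.

All boundary surfaces of $P$ are planar. So $\partial P$ bounds a handlebody in which the cusp annuli bound disjoint discs that cut it into balls. Fill each boundary component of $M_0$ with this handlebody, and call the resulting closed manifold $\widehat M$.

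We claim that, for large $r$, $\widehat M$ is hyperbolic and the handlebodies are $\pi_1$-injective. Give the handlebody any Schottky structure. Outside a smooth convex core, both its end and the end of $P^+$ have a metric $dt^2+e^{2t}g_t$ on $\partial P\times[0,\infty)$, where $g_t$ converges smoothly. Interpolate slowly between the two over $r/3\leq t\leq2r/3$. The sectional curvatures tend to $-1$ as $r\to\infty$. So $\widehat M$ has a negatively curved metric in which the cores of the handlebodies are convex, and the claim follows from geometrization.

By Agol \cite{Ag2}, a closed hyperbolic $3$-manifold is virtually fibered, and its group is virtually special and so virtually retracts onto cyclic subgroups. Hence $\widehat M$ has a finite regular fibered cover in which every component of the preimage of the handlebodies has non-zero image in $H_1(\,\cdot\,;\Q)$. Fibered classes form an open set, so some primitive fibered class $\phi$ is non-zero on all of these components. The corresponding infinite cyclic cover is $S\times\R$, for a closed surface $S$. We embed it in $S^3$ as a collar of a Heegaard surface. Every component of the preimage of the handlebodies runs out of both ends.

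Let $M_1$ be the preimage of $M_0$ in the finite cover. Each boundary surface of $M_0$ lies in a ball in $\widehat M$. So it lifts homeomorphically to $M_1$, and $\phi$ vanishes on the lifts. Thus $\phi$ is dual to a surface in $M_1$ with boundary in the cusp annuli.

Compress this surface, and compress it along annuli into the cusps, until it is incompressible and has no accidental parabolics. Discard inessential components, and then the components corresponding to a maximal tree of the dual graph. We are left with disjoint surfaces $S_1,\dots,S_l$ whose complement $T$ is connected, with $\phi$ vanishing on $T$. They are quasi-Fuchsian, because $M_1$ is geometrically finite of infinite volume.

The preimage of $M_1$ in $S\times\R$ is tiled by copies $T_j$ of $T$, for $j\in\Z$. Let $Z_n=T_1\cup\dots\cup T_n$. This is a block. Every tile touches a handlebody, and every handlebody reaches both sides of $S\times\R$ in $S^3$. So each component of $Z_n$ has connected complement in $S^3$, and hence connected boundary.

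The boundary surfaces of $Z_n$ are $n$ copies of those of $M_1$, together with some sides of the $S_j$. For large $n$, the number of copies of each side does not depend on $n$. Cap these sides by Proposition \ref{cap}(b), with caps depending only on their types. The double is the required $P^{(n)}$.
\end{proof}

\subsection{Matching ports with sockets}
Cap the manifold of $\Delta$ by Proposition \ref{cap}(a), and let $P_0$ be the double. It is good and has no sockets.

Choose connected good blocks $P_1,\dots,P_l$ without sockets whose vectors form a basis for the span of the vectors of all good blocks without sockets. Apply Lemma \ref{sockets} to each $P_j$, obtaining blocks $P_j^{(n)}$, an integer $k_j$ in the role of $m$, and a vector $\mathbf b_j$. Filling all sockets of $P_j^{(n)}$ with copies and mirror images of $P_j$ gives a good block without sockets whose vector is $\mathbf b_j$. So $\mathbf b_j$ lies in this span, and there are integers $t\geq1$ and $a_j$ with
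$$t\Big(\mathbf v(P_0)+\sum_j\mathbf b_j\Big)=\sum_ja_j\mathbf v(P_j).$$
These integers do not depend on $n$. Choose $n$ so large that $tk_jn\geq a_j$ for all $j$.

Take $t$ copies of $P_0$, $t$ copies of each $P_j^{(n)}$, and $tk_jn-a_j$ copies of each $P_j$. Their ports add up to $\sum_jtk_jn\,\mathbf v(P_j)$, which exactly matches their sockets. Glue each port to a socket by an element of $\PGL(2,\OO)$.

Let $E$ be a component containing a copy of $P_0$. It is geometrically finite, and its group lies in $\PGL(2,\OO)$ and contains $\Delta$. Its boundary surfaces are all thrice-punctured spheres. By (2), it embeds in $S^3$ and has connected boundary. \qed

\section{Questions and comments}\label{questions}

\noindent{\bf Knots:} We have no control on the number of components of our links, and the argument does not produce knots. In view of \cite{RR}, we ask:

\medskip
\noindent{\bf Question 1:} {\em Is every algebraic number outside $[-2,2]$ a trace in some hyperbolic knot group?}

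\medskip
\noindent{\bf Other fields:} Both hypotheses on $k$ are used. Closure under conjugation lets us reflect without enlarging the field. The number $i$ enters through the patterns of \S\ref{details} and the octahedra of \S\ref{basic}. In particular, we do not prove Neumann's conjecture in full.

\medskip
\noindent{\bf Question 2:} {\em Is every imaginary quadratic field the trace field of a hyperbolic link?}

\medskip
\noindent{\bf Integral traces:} The construction depends on inverting the primes of $N$, both to change the scale of a pattern and to push out of the cusps of $\G$.

\medskip
\noindent{\bf Question 3:} {\em Is every number field contained in the trace field of a hyperbolic link with integral trace?}

\begin{thebibliography}{99}

\bibitem{Ag1} I. Agol, {\em Small 3-manifolds of large genus}, Geom. Dedicata {\bf 102} (2003), 53--64.

\bibitem{Ag2} I. Agol, {\em The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. {\bf 18} (2013), 1045--1087.

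\bibitem{Bo} L. Bowen, {\em Free groups in lattices}, Geom. Topol. {\bf 13} (2009), 3021--3054.

\bibitem{Brock} J. F. Brock, {\em The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. {\bf 16} (2003), 495--535.

\bibitem{Br} R. Brooks, {\em Circle packings and co-compact extensions of Kleinian groups}, Invent. Math. {\bf 86} (1986), 461--469.

\bibitem{ChD} E. Chesebro and J. DeBlois, {\em Algebraic invariants, mutation, and commensurability of link complements}, Pacific J. Math. {\bf 267} (2014), 341--398. See also arXiv:0708.1184.

\bibitem{Fox} R. H. Fox, {\em On the imbedding of polyhedra in 3-space}, Ann. of Math. {\bf 49} (1948), 462--470.

\bibitem{KM} J. Kahn and V. Markovic, {\em The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. {\bf 182} (2015), 1--72.

\bibitem{MR} C. Maclachlan and A. W. Reid, {\em The Arithmetic of Hyperbolic 3-Manifolds}, Graduate Texts in Math. {\bf 219}, Springer, 2003.

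\bibitem{Mas} B. Maskit, {\em Kleinian Groups}, Grundlehren Math. Wiss. {\bf 287}, Springer, 1988.

\bibitem{MMT} J. S. Meyer, C. Millichap and R. Trapp, {\em Arithmeticity and hidden symmetries of fully augmented pretzel link complements}, arXiv:1811.00679.

\bibitem{Neu} W. D. Neumann, {\em Realizing arithmetic invariants of hyperbolic 3-manifolds}, Contemp. Math. {\bf 541}, Amer. Math. Soc., 2011; arXiv:1108.0062.

\bibitem{RR} A. W. Reid and N. Rouse, {\em Infinitely many knots with non-integral trace}, arXiv:2009.01481.

\bibitem{Th} W. P. Thurston, {\em The theory of foliations of codimension greater than one}, Comment. Math. Helv. {\bf 49} (1974), 214--231.

\bibitem{Va} L. N. Vaserstein, {\em On the group $\SL_2$ over Dedekind rings of arithmetic type}, Math. USSR-Sb. {\bf 18} (1972), 321--332.

\end{thebibliography}

\end{document}
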